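# Synchronization of graphs is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n$, the weights for which the homogeneous Kuramoto model on $n$ vertices synchronizes from almost every initial condition are shown to form a semialgebraic set. Polynomial inequalities describing this set can be computed from $n$. As a consequence, there is an algorithm that decides whether a graph synchronizes, which answers a question raised by E. Canale in 2022. Moreover, every graph that fails to synchronize has a semialgebraic trapping region whose orbits never reach consensus.

> **A network of identical oscillators is called synchronizing when a random initial state ends up in phase with probability one. This property has been studied through sufficient conditions, such as a large minimum degree, and through examples with stable patterns. It was not known whether any finite procedure could settle it for every network. The obstacle is that an equilibrium can attract a positive volume of initial states without being stable. We show that all the orbits that fail to synchronize end in finitely many regions defined by polynomial inequalities. Each region either traps an open set or retains a set of volume zero, and an algorithm can find the regions and tell the two kinds apart.**

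## I. Introduction

In 2012 Taylor [1] proved that graphs of large enough minimum degree synchronize. The threshold, called the critical connectivity, was bounded above by $3/4$ by Kassabov, Strogatz and Townsend [2] and below by $11/16$ by Canale [3]. In 2026 Lepsveridze and Zhang [4] showed that spurious local minima already disappear below $3/4$, and O'Keeffe [5, 6] placed the threshold between $0.6929$ and $0.717$.

Much less is known about recognizing a given synchronizing graph. Taylor [7] proved that detecting a non-consensus linearly stable equilibrium is NP-hard for weighted graphs, and Canale [3] extended this to simple graphs. The latter paper ends by asking whether synchronization itself is computable at all.

The existence of a spurious local minimum of the energy is a first-order statement about real numbers, so Tarski's algorithm decides it. Synchronization is a different matter, because a degenerate saddle can attract an open set, as the origin does for $\dot x=-x^2$. Degenerate saddles do occur on graphs, and the main work in [6] is to analyse one family of them, of cubic type. Nor can one appeal to a general theory, since stability of polynomial vector fields has recently been proved undecidable [8, 9].

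In this work we answer Canale's question affirmatively, with no restriction on the equilibria. We prove more: for each $n$ the synchronizing weights form a computable semialgebraic set (Theorem 1).

The proof replaces orbits by points of ordered differential fields, encloses each such point in an isolating block, and extracts a finite list of blocks by logical compactness. Blocks and cone conditions are classical [10, 11]. The use of valuations to study orbits follows Cano, Moussu and Rolin [12], and Lemma 1 adapts an argument of Grigoriev and Singer [13].

We also need to know that orbits do not oscillate. This is a polynomial case of the finiteness conjecture of [14]; see [15] for its status. Knowing no published proof, we prove the case we need in the Appendix. That proof uses the talweg method [16, 17], control functions in the spirit of [14], and the theory of Hardy fields [18–20].

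## II. Preliminaries

### A. Graphs and the homogeneous Kuramoto model

A *weighted graph* on $n$ vertices is a vector $w=(w_{ij})\in\mathbb R^{\binom n2}$. Simple graphs have weights $0$ and $1$, but we allow any sign. The model
$$\dot\theta_i=\sum_j w_{ij}\sin(\theta_j-\theta_i)$$
is the gradient flow on $\mathbb T^n$ of $U=\sum_{i<j}w_{ij}(1-\cos(\theta_i-\theta_j))$, so every orbit converges [21]. The function
$$S=\sum_{i<j}\bigl(1-\cos(\theta_i-\theta_j)\bigr)$$
vanishes exactly at consensus. The graph *synchronizes* if $S\to0$ along almost every orbit.

We adjoin time as a coordinate and work on $X=\mathbb T^n\times\mathbb R$ with the field $F=(-\nabla U,1)$. In the variables $\cos\theta_i,\sin\theta_i,t$, the space $X$ is algebraic and $F$ is polynomial. Standard facts on semialgebraic sets [22] are used freely.

### B. Hardy fields and formal orbits

A *Hardy field* is a field of germs of real functions at $+\infty$ that is closed under differentiation. It is ordered by eventual sign. We write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, and $f\asymp g$ for $f\preceq g\preceq f$. The following is proved in the Appendix.

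**Proposition 1.** *Along every orbit, the germs $t,\cos\theta_i,\sin\theta_i$ lie in a real closed Hardy field containing $\mathbb R$.*

The relations $\preceq$ and $\prec$ make sense in any ordered field with a convex valuation ring $\mathcal O$. A *formal orbit* is a real closed differential field $L$ with such a ring, together with a point $p=(w,\theta,t)$ of $\mathbb R^{\binom n2}\times X$ having coordinates in $L$, such that:

- **(H1)** if $0<g\prec1$, then $g'<0$;
- **(H2)** if $g\preceq1$ and $0\ne k\prec1$, then $g'\prec k'/k$;
- **(H3)** $w'=0$, $(\theta,t)'=F$, $t>0$, $t\succ1$ and $S\succeq1$.

These form a computable list of first-order axioms. Hardy fields satisfy (H1) and (H2). So, by Proposition 1, every orbit that does not tend to consensus defines a formal orbit.

## III. Blocks

Fix $w$. A *block of index $\kappa$* is a semialgebraic set $\Omega\subset X$ with nonempty interior, together with the following semialgebraic $C^2$ data defined near $\Omega$:

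- coordinates $(a,b)$ in which $\Omega=D\times Y$, where $D\subset\mathbb R^\kappa$ is a product of closed unit balls and $Y$ is given inside an open set by finitely many inequalities $g_j(b)\le0$;
- positive functions $\phi,\chi,\mu_1,\dots,\mu_r$;
- a field of quadratic forms $Q$.

Writing $\partial$ for the Lie derivative along $F/\phi$, we require on $\Omega$:

- **(B1)** $F$ points strictly outwards on each face of $D$, and $\partial g_j<0$ where $g_j=0$.
- **(B2)** For some integer $C\ge1$ we have $\partial\mu_1=-\mu_1$, $t\ge\mu_1^{-1/C}$, and $|\partial\log\mu_i|\le\mu_{i-1}^{-C}$ for $i\ge2$. The sets $\Omega\cap\{\mu_r\ge\epsilon\}$, $\epsilon>0$, are compact.
- **(B3)** $\partial Q-Q$ is positive definite, $Q\le|da|^2$, and $Q$ is positive definite on $\{db=0\}$.
- **(B4)** $\chi\le S$ and $\partial\chi\ge0$.

**Proposition 2.** *If $\kappa=0$, every orbit starting in $\Omega$ stays in $\Omega$ and does not tend to consensus. If $\kappa\ge1$, the points whose orbits stay in $\Omega$ form a null set.*

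*Proof.* Let $\tau$ be the time of $F/\phi$. By (B2), the $\mu_i$ are successively bounded below on bounded $\tau$-intervals, so orbits in $\Omega$ remain in compact subsets during such intervals. By (B1), an orbit either leaves through a face of $D$ or stays for all $\tau\ge0$. In the latter case $t\to\infty$. With (B4), this settles the case $\kappa=0$.

Let $\kappa\ge1$ and fix $b$. Let $D_\tau$ be the compact set of $a\in D$ for which the orbit of $(a,b)$ stays in $\Omega$ during $[0,\tau]$. Let $\pi_\tau:D_\tau\to D$ give its $a$-coordinate at time $\tau$. By (B3), there is $c>0$ with
$$|d\pi_\tau(v)|^2\ge e^\tau Q(v)\ge c\,e^\tau|v|^2 .$$
By (B1), points mapped to the interior of $D$ are interior to $D_\tau$. Over the interior of $D$, the map $\pi_\tau$ is therefore a proper local diffeomorphism, hence a covering.

The number of preimages of the centre is locally constant in $\tau$, by compactness and the implicit function theorem, so it equals one. The inverse of $\pi_\tau$ thus has Lipschitz constant $O(e^{-\tau/2})$. It follows that at most one point of $D\times\{b\}$ stays forever, and Fubini's theorem finishes the proof. ∎

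A *family of blocks* is a semialgebraic subset of $\mathbb R^{\binom n2}\times X$, with semialgebraic data, all defined over $\mathbb Q$, whose nonempty fibres over $w$ are blocks of one fixed index. A *thin set* is a semialgebraic subset of the same space, defined over $\mathbb Q$, whose fibres have empty interior. Both properties can be checked by Tarski's algorithm.

## IV. Every formal orbit lies in a block

**Proposition 3.** *The point of every formal orbit belongs to a thin set or to a family of blocks.*

The proof takes up this section. Replace $L$ by the algebraic closure of $\mathbb Q(p)$ in $L$. If $\cos\theta_1,\dots,\cos\theta_n,t$ are algebraically dependent over $\mathbb Q(w)$, then $p$ lies in a thin set, so assume that they are not.

Choose among the weights a transcendence basis $c^0$ of $\mathbb Q(w)$. Then $p$ is a generic point of $\mathbb R^{|c^0|}\times X$. Each element of $L$ is the value at $p$ of a semialgebraic function, smooth near $p$, which we denote by the same letter. A *neighbourhood* of $p$ is a semialgebraic set over $\mathbb Q$ containing $p$. Thus every inequality true in $L$ holds on a neighbourhood.

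We shall build a set satisfying (B1)–(B4) in this space, with $c^0$ among the coordinates $b$. Since $c^0$ is constant along orbits, its slices form the required family.

### A. Levels

As $L$ has finite transcendence degree, the convex rings containing $\mathcal O$ form a finite chain $\mathcal O=\mathcal O_0\subsetneq\dots\subsetneq\mathcal O_r=L$. Here $r\ge1$, because $t\succ1$. By (H1), $\mathbb Q(w)\subset\mathcal O$.

Put $k_r=L$, and let $k_{i-1}$ be a maximal subfield of $k_i\cap\mathcal O_{i-1}$ containing $\mathbb Q(w)$. Then $k_i$ is real closed and is a copy of the residue field of $\mathcal O_i$. For $i\ge1$ it carries a real-valued valuation $v_i$ with residue field $k_{i-1}$. Choose $0<\mu_i\in k_i$ with $v_i(\mu_i)=1$, and set
$$\phi=-\mu_1'/\mu_1,\qquad \partial g=g'/\phi,\qquad \omega_i=-\partial\mu_i/\mu_i .$$

By (H2), $\partial g\prec1$ for $g\in\mathcal O$. Applying this to small powers of $\mu_i$ gives $\omega_i\in\mathcal O_{i-1}$. By (H1), $\omega_1=1$, and $\omega_i/\omega_{i-1}$ exceeds every integer. Comparison with powers of $\mu_i$ shows that a unit $g$ of $\mathcal O_i$ has $|\partial g/g|\le C\omega_i$ for some integer $C$. If $g$ is not a unit of $\mathcal O_{i-1}$, then also $|\partial g/g|\ge\omega_i/C$.

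Hence $\partial$ preserves each $\mathcal O_i$ and its maximal ideal, and induces a derivation $\partial_i$ on $k_i$. We have $\partial_0=0$. For $i\geq1$:

- **(a)** $v_i(\partial_ig)\ge v_i(g)$. If $g>0$ and $v_i(g)>0$, then $\partial_ig/g$ has valuation $0$ and negative residue.
- **(b)** Call an element *finite* if it is bounded by an integer. Derivatives of finite elements are finite.

When working at one level we write $k,v,\mu,\partial$ for $k_i,v_i,\mu_i,\partial_i$, and $\bar k,\bar\partial$ for $k_{i-1},\partial_{i-1}$.

Choose transcendence bases inductively, starting from a basis $c\supset c^0$ of $k_0$. Let $u$ be the basis of $\bar k$. Let $m_1=\mu,m_2,\dots,m_s$ be positive elements whose valuations are positive and form a $\mathbb Q$-basis of the value group. Complete $(u,m)$ to a transcendence basis $p_i=(u,m,x)$ of $k$, and put $y=(u,\log m)$.

### B. Expansions

Let $\mathcal A$ be the ring of finite sums of *monomials* $\bar g\,m^q$, with $\bar g\in\bar k$ and $q\in\mathbb Q^s$.

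**Lemma 1.** *$\mathcal A$ is dense in $k$ for the valuation $v$.*

*Proof.* Let $D_0$ be the derivation of $\mathcal A$ that extends $\bar\partial$ and sends $m_j$ to $m_j$ times the residue of $\partial m_j/m_j$. It multiplies each monomial by an element of $\bar k$. By the chain rule, there is $\eta>0$ with $v(\partial f-D_0f)\ge v(f)+\eta$ for all $f\in\mathcal A$.

Given $g\in k$, subtract leading monomials $a_1,a_2,\dots$ in turn. Suppose that their valuations $s_j$ increase to a finite limit $\sigma$. After discarding the first terms, $v(g)>\sigma-\eta$. Let $d$ be the transcendence degree of $k$, and put
$$g_J=a_1+\dots+a_J,\qquad \vec g=(\partial^lg)_{l=0}^d,\qquad \vec g_J=(D_0^lg_J)_{l=0}^d .$$
Then $v(\vec g-\vec g_J)\ge s_{J+1}$.

Take a nonzero rational polynomial $P$ with $P(\vec g)=0$, and let $P_\alpha$ denote its partial derivatives. Among the $\alpha\ne0$ that minimize $v(P_\alpha(\vec g))+|\alpha|\sigma$, choose one with $|\alpha|$ maximal. Replace $P$ by a derivative of order $|\alpha|-1$ of which $P_\alpha$ is a derivative, and divide by a monomial. We obtain $P$ over $\mathcal A$ with
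$$v(P(\vec g))\ge\sigma,\qquad v(\nabla P(\vec g))=0,\qquad v(P_\alpha(\vec g))+|\alpha|\sigma>\sigma\quad(|\alpha|\ge2).$$

Let $(e_l)$ be the residue of $\nabla P(\vec g)$, and let $\mathcal D=\sum e_lD_0^l\neq0$. For large $J$, Taylor's formula gives
$$P(\vec g_J)\equiv\sum_l e_l\,(D_0^lg_J-\partial^lg)$$
modulo terms of valuation at least $\sigma$. So, for a fixed large $J_0$ and all $J>J_0$,
$$v\Bigl(P(\vec g_{J_0})+\sum_{J_0<j\le J}\mathcal Da_j\Bigr)\ge s_{J+1}.$$
Now $P(\vec g_{J_0})$ is a finite sum of monomials, and $\mathcal Da_j$ is zero or a monomial of valuation $s_j$. Hence $\mathcal Da_j=0$ for all large $j$.

By (a), the nonzero constants of $D_0$ in the fraction field of $\mathcal A$ have valuation $0$. So the $a_j$ are linearly independent over these constants. This is impossible for infinitely many solutions of one linear differential equation. ∎

Consequently, the derivations $\partial/\partial y_j$ of $\mathcal A$, which do not lower valuations, extend to the completion $\hat k$ of $k$. This completion is real closed and satisfies (a) and (b).

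### C. The linearized equation

Call a differential module *symmetric* if, in some basis, the matrix of its connection $\nabla$ is a symmetric matrix plus a matrix with finite entries. By (b), this form is preserved by orthogonal changes of basis. So the symmetric part can be made diagonal, and submodules and quotients of symmetric modules are symmetric.

A block triangular matrix with diagonal blocks of this form also defines a symmetric module. Indeed, multiplying the successive groups of basis vectors by suitable powers of a large element makes the off-diagonal entries finite, and adds only a diagonal matrix.

Let $E_i$ be the module of differentials of $k_i$ over $\mathbb Q$, with $\nabla dg=d(\partial_ig)$. The map $dg\mapsto\sum(\partial g/\partial y_j)\,dy_j$ sends $E_i\otimes\hat k$ onto a module $T$ with basis $dy$. Its kernel has basis $dx-(\partial x/\partial y)\,dy$. Let $A$ be the matrix of $\nabla$ in that basis.

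**Lemma 2.** *For $1\le i\le r$, the module $E_i$ is symmetric, and hence so is the module defined by $A$.*

*Proof.* For $i=r$, use the basis $dc^0$, $d\log\mu_1$, $\alpha_j=d\theta_j-F_j\,dt$. The connection kills $dc^0$ and $d\log\mu_1$. Since $\alpha_j(F)=0$, we have $\nabla\alpha=-\phi^{-1}U''\alpha$ modulo $dc^0$, and the Hessian $U''$ is symmetric.

Suppose that $E_i$ is symmetric, with $i\ge2$. Then so is $T$. Fix an orthonormal basis of $T$ exhibiting this. The lattice spanned by $dy$ over the valuation ring is stable under $\nabla$, and its reduction contains $E_{i-1}$ as a submodule. It suffices to show that this reduction is symmetric.

Gram–Schmidt, taking a longest vector at each step, gives an orthogonal basis $l_je_j$ of the lattice, with the $e_j$ orthonormal. We may take the $l_j$ of the form $m^q$. If $\Sigma$ is the matrix of $\nabla$ in the basis $e_j$, then its matrix in the basis $l_je_j$ has entries
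$$\Sigma_{jh}\,l_j/l_h+\delta_{jh}\,\partial l_j/l_j ,$$
all of nonnegative valuation. If $v(l_j)<v(l_h)$, then $v(\Sigma_{jh})>0$. Hence $v(\Sigma_{hj})\ge0$, and the entry $(h,j)$ reduces to zero. So the reduced matrix is block triangular, and its diagonal blocks are symmetric up to finite entries. ∎

### D. Construction of the block

Take an open neighbourhood $\bar U$ of $u$, rationals $\beta_j<v(m_j)<\alpha_j$ for $j\ge2$, and a vector $x_N$ over $\mathcal A$ with $v(x-x_N)>N$. They define a *horn*
$$u\in\bar U,\qquad \mu^{\alpha_j}\le m_j\le\mu^{\beta_j},\qquad |x-x_N(u,m)|\le\mu^N .$$
We call the middle inequalities the *wedge*. Statements about a horn are meant as $\mu\to0$, locally uniformly in $u$.

Every neighbourhood of $p_i$ contains a horn. Indeed, for a nonzero polynomial $P$ and large $N$, the element $P(u,m,x_N)$ of $\mathcal A$ has the same leading monomial as $P(p_i)$. On a thin wedge, that monomial dominates the others and the error caused by $x-x_N$.

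For an open set $U_0=\{P_1>0,\dots,P_l>0\}$ of $c$-space, put $\mu_0=(2+|c|^2+\sum1/P_j)^{-1}$.

**Lemma 3.** *Every neighbourhood of $p_i$ contains a neighbourhood $\Omega_i$ given, in suitable coordinates, by $c\in U_0$ and, for each level $1\le j\le i$, by a wedge and inequalities*
$$0<\mu_j\le\mu_{j-1}^{M_j},\qquad |\zeta_j^+|\le1,\qquad|\zeta_j^-|\le1 .$$
*With $a=(\zeta_j^+)_j$, the field $\partial_i$ satisfies (B3) for some form $Q_i$. It satisfies (B1) on all faces except possibly the faces $\mu_j=\mu_{j-1}^{M_j}$.*

*Proof.* For $i=0$, take $Q_0=-|dc|^2$. Let $i\ge1$. Below, $C$ denotes constants independent of $N$.

*Coordinates.* Write $\partial y=F_y(y,x)$ and $\partial x=F_x(y,x)$. Fix a horn inside the given neighbourhood on which these functions, and their derivatives up to order three, are $O(\mu^{-C})$. By Lemmas 1 and 2, there are matrices $P$ and $\Lambda$ over $\mathcal A$, with $P$ invertible and $\Lambda$ diagonal, such that $(\partial P+PA)P^{-1}-\Lambda$ has finite entries.

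Let $N$ be large, choose $x_N$ with $v(x-x_N)>3N$, and put
$$z=x-x_N,\qquad\zeta=\mu^{-N}Pz .$$
Then $\partial z=\Phi(y,z)$, where $\Phi=F_x-(\partial x_N/\partial y)F_y$. Since $v(\partial z)>3N$, we have $v(\Phi(y,0))\ge3N-C$. Moreover $\Phi_z(y,0)\to A$ as $N\to\infty$.

After shrinking $\bar U$ and the wedge, Taylor's formula in $z$ gives, for $|\zeta|\le2$,
$$\partial y=\bar F(u)+\mathcal E_0(y)+\mathcal E_1(y,\zeta),\qquad \partial\zeta=B(y)\zeta+\mathcal E_2(y,\zeta).\tag{1}$$
Here $\bar F$ is the residue of $F_y$, and
$$\mathcal E_0=O(\mu^\eta),\qquad B=O(\mu^{-C}),\qquad\mathcal E_1,\mathcal E_2=O(\mu^{N-C}),$$
with a rational $\eta>0$ independent of $N$. The first derivatives obey the same bounds, because $\partial/\partial y$ does not lower valuations. Finally,
$$|B-N\omega-\Lambda|\le C,$$
where $\omega\ge1$ is the residue of $-\partial\mu/\mu$.

*Faces.* Each diagonal entry $\lambda$ of $\Lambda$ either satisfies $\lambda\ge-C\omega$, or is less than $-M\omega$ for all integers $M$. Split $\zeta=(\zeta^+,\zeta^-)$ accordingly. For large $N$, both $\lambda+N\omega$ and $\lambda+N\omega/2$ are at least $N/4$ in the first case, and at most $-N/4$ in the second. So the field points outwards on $|\zeta^+|=1$ and inwards on $|\zeta^-|=1$.

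By (a), the logarithmic derivatives of $m_j\mu^{-\beta_j}$ and $\mu^{\alpha_j}/m_j$ have negative residues. So, for small $\bar U$, the field points inwards on the faces of the wedge.

Now apply the induction hypothesis to $\bar U$, obtaining $\Omega_{i-1}$ and $Q_{i-1}$. By (1), the faces of $\Omega_{i-1}$ covered by that hypothesis keep their type for small $\mu$.

*The form.* Put
$$V_1=du,\qquad V_2=\mu^{\eta/2}\,d\log m,\qquad V_3=\mu^{N/2}d\zeta,$$
$$Q_i=Q_{i-1}(V_1)-|V_2|^2+|V_3^+|^2-|V_3^-|^2 .$$
Differentiating (1) gives, up to errors $o(|V|)$ as $\mu\to0$,
$$\partial V_1=\frac{\partial(\bar\partial u)}{\partial u}V_1,\qquad\partial V_2=-\frac{\eta\omega}2V_2,\qquad\partial V_3=\Bigl(B-\frac{N\omega}2\Bigr)V_3 .$$
Therefore
$$\partial Q_i-Q_i\ge(\bar\partial Q_{i-1}-Q_{i-1})(V_1)+|V_2|^2+(N/2-C)|V_3|^2-o(|V|^2),$$
which is positive definite for small $\mu$. The other two parts of (B3) are immediate.

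*The last inequality.* Over the compact set $\Omega_{i-1}\cap\{\mu_{i-1}\ge\epsilon\}$, all the above holds for $\mu<\mu_*(\epsilon)$, where $\mu_*$ is positive, monotone and semialgebraic. Choose $M_i$ with $\epsilon^{M_i}<\mu_*(\epsilon)$ on $(0,1/2]$. ∎

*Proof of Proposition 3.* For a small rational $\eta>0$ and a large $C$, the following hold in $L$:

- the inequalities in (B2);
- (B4) with $\chi=S-\mu_1^\eta>0$, because $S\asymp1$ and $\partial S\prec1$;
- $|\partial c|\le\mu_1^\eta$;
- $\omega_j\ge\vartheta\,\omega_{j-1}>0$ for $j\ge2$, where $\vartheta$ is either $\mu_1^{-\eta}$ or an element of $k_0$ that exceeds every integer.

Apply Lemma 3 with $i=r$ to a neighbourhood on which they hold. Then shrink $U_0$, by adding polynomials $P_j$, and increase $M_1$, until $\vartheta>M_j$ on the region for all $j\ge2$. The faces $\mu_j=\mu_{j-1}^{M_j}$ with $j\ge2$ now satisfy (B1).

On the face $\mu_1=\mu_0^{M_1}$ we have $|\nabla\log\mu_0|\le\mu_0^{-C}$, and so
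$$\partial\log(\mu_1\mu_0^{-M_1})\le-1+M_1\mu_0^{M_1\eta-C}.$$
This is negative for large $M_1$, since $\mu_0\le1/2$. The compactness in (B2), and the nonempty interior of each nonempty slice, follow from the shape of the region. ∎

## V. Deciding whether a graph synchronizes

**Theorem 1.** *For every $n$, the set of $w\in\mathbb R^{\binom n2}$ that synchronize is semialgebraic over $\mathbb Q$, and an algorithm computes a description of it from $n$. In particular, it is decidable whether a graph synchronizes.*

*Proof.* Add to the axioms of formal orbits the statements "$p\notin\Omega$", where $\Omega$ runs over all thin sets and all families of blocks. These statements can be enumerated by an algorithm. By Proposition 3, the resulting theory has no model. By Gödel's completeness theorem, a search through all formal proofs eventually finds a contradiction.

That proof mentions finitely many sets $\Omega^1,\dots,\Omega^h$, and the point of every formal orbit lies in one of them. Fix a real $w$. By Proposition 1, every orbit that does not tend to consensus eventually stays in one of the fibres $\Omega^j_w$.

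If one of these fibres is a block of index $0$, then $w$ does not synchronize, by Proposition 2. Otherwise, the points that stay forever in one of the fibres form a null set. So do their preimages under the flow at integer times, and $w$ synchronizes.

Hence the non-synchronizing weights are exactly the projection of the families of index $0$ in the list. Quantifier elimination computes this projection. ∎

## VI. Consequences

For fixed $n$, synchronization is decided by evaluating finitely many fixed polynomials at the weights. It can therefore be tested in time polynomial in the size of rational weights.

Projecting a block of index $0$ to the torus gives a certificate of failure.

**Corollary 1.** *A weighted graph fails to synchronize if and only if there is a forward invariant semialgebraic subset of $\mathbb T^n$, with nonempty interior, in which no orbit tends to consensus. In particular, if a dense set of initial conditions tends to consensus, then almost every initial condition does.*

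The proofs apply unchanged when $U$ is any trigonometric polynomial with coefficients $w$, and $S$ is any nonnegative trigonometric polynomial with rational coefficients. This covers gradient models with higher harmonics or many-body couplings.

Our algorithm is an unbounded search, and we have no estimate of its running time. The exact complexity of the problem, and the combinatorial characterization also asked for in [3], remain open.

## Appendix: Proof of Proposition 1

Regard the phases as unit vectors $z_j\in\mathbb R^2$. The Kuramoto flow is the restriction to the torus of the Euclidean gradient flow of the polynomial
$$f=U-\tfrac12\sum_j(|z_j|^2-1)\,z_j\cdot\nabla_jU .$$
So it suffices to prove that *every bounded solution $\gamma$ of $\dot\gamma=-\nabla f(\gamma)$, with $f$ a polynomial on $\mathbb R^n$, has its coordinates in a maximal Hardy field.*

### 1. Conventions

Let $K$ be a maximal Hardy field. It contains $\mathbb R$ and $t$, is real closed, and is closed under exponentiation and integration. A first-order statement about ordered fields holds in $K$ exactly when it holds in $\mathbb R$ at all large times. Inequalities between germs are meant for large $t$.

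Write $k^\dagger=k'/k$ and $\hat k=\max(k,1/k)$. Let $I$ be the convex group of integrable elements, that is, of derivatives of bounded elements. It has no largest order of magnitude, and its complement has no smallest one. We use l'Hôpital's rule, together with
$$g\preceq k\ \Rightarrow\ g'-k^\dagger g\in kI,\qquad\qquad 0<k\not\asymp1\ \Rightarrow\ k^\dagger\prec\hat k^{\delta}\ \text{ for all real }\delta>0.\tag{A1}$$

We study solutions, defined for all large $t$, of
$$\dot x=-\nabla h(x),\qquad h\in K[x].$$
Three operations preserve this class:

- subtracting an element of $K$ from $h$;
- substituting $x=y+a\xi$, with $y\in K^n$ and $a\in K^{>0}$, which replaces $h$ by $a^{-2}h(y+a\xi)+a^{-1}y'\cdot\xi+\frac12a^\dagger|\xi|^2$;
- passing to a new time $\int\phi$, with $0<\phi\notin I$, which divides $h$ by $\phi$.

Put $\rho=|x|$ and $E=h(x)$. Let $h_t$ be obtained by differentiating the coefficients of $h$, and put $\Delta=h_t-\frac12|\nabla h|^2$. For $z\in K^n$ we have $h_t(z)=h(z)'-\nabla h(z)\cdot z'$. Hence
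$$\dot E=\Delta(x)-\tfrac12|\nabla h(x)|^2,\qquad \Delta(z)\le h(z)'+\tfrac12|z'|^2 .\tag{A2}$$
By transfer, a semialgebraic inequality checked at all points of $K^n$ also holds along $x$.

A *gap* is a partition $K^{>0}=A\cup B$ into nonempty sets $A<B$, both invariant under multiplication by positive reals. *Near the gap* means on some interval $[a,b]$ with $a\in A$ and $b\in B$.

Near a gap, every nonzero polynomial is dominated by one of its terms. So every semialgebraic function is continuous there and, by the Newton polygon, is zero or within a constant factor of a monomial $cR^\beta$. The same holds in two variables, near a pair of cuts, whenever it holds for polynomials.

### 2. Localizing the energy

Let $G(\ell,R)$ be the minimum of $|\nabla h|$ on $\{h=\ell,\ |z|\le R\}$, or $\infty$ if this set is empty. Choose a semialgebraic minimizer $\zeta(\ell,R)$.

For fixed $R$, the levels attained split into boundedly many intervals on which $\zeta$ is $C^1$ with monotone coordinates. Since $\nabla h(\zeta)\cdot\zeta_\ell=1$, on each of them a sum $\psi=\sum\pm\zeta_i$ satisfies $\psi_\ell\ge1/G$. So, at each time,
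$$\int\frac{d\ell}{G(\ell,R)}\le CR .\tag{A3}$$
The set $Z(R,\epsilon)=\{\ell:G(\ell,R)\le\epsilon\}$ is a finite union of closed intervals. By (A3), its total length $\lambda(R,\epsilon)$ is at most $CR\epsilon$.

**Lemma 4.** *Let $R,\epsilon,\theta\in K^{>0}$ satisfy $\rho\le R$, $\epsilon\succ R'$ and $\epsilon/R\notin I$. Then $E$ is eventually within $\theta$ of one fixed component of $Z(R,\epsilon)$.*

*Proof.* By (A1), points $z\in K^n$ of the ball have $z'\prec\epsilon$. Let $\ell\in K\setminus Z$. At such points with $h(z)=\ell$, the derivative of $h-\ell$ along the flow is $-\nabla h\cdot(z'+\nabla h)<0$. So $E-\ell$ eventually has constant sign.

If the lemma failed, $E$ would eventually stay in an interval outside $Z$ on which $\psi$ is defined and $C^1$. By cell decomposition, we may take $\psi$ to be $C^1$ jointly in $t$ and $\ell$. The function $\Psi=\psi(h)/R$ is bounded. At points $z\in K^n$, its derivative along the flow is
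$$\Psi(z)'-R^{-1}\psi_\ell\,\nabla h\cdot(z'+\nabla h)\le\Psi(z)'-\frac{\epsilon}{2R}\le-\frac{\epsilon}{4R}.$$
The last expression is not integrable, a contradiction. ∎

### 3. Slowly growing solutions converge

**Lemma 5.** *Suppose that $\rho\prec b$ for every $b\succ1$ in $K$. Then $x$ has a limit $x_\infty$, and $x-x_\infty\preceq\theta$ for some $\theta\prec1$ in $K$.*

*Proof.* Let $R$ be near the gap above the bounded elements, and $\epsilon$ near the gap above $I$. For $j\ne0$, a monomial $c\epsilon^j$ is, near the second gap, below $\eta$ or above $1/\eta$ for a fixed $\eta\prec1$. Keeping $R\le\log(1/\eta)$, we see that every nonzero polynomial in $(R,\epsilon)$ is dominated by one term.

So $\lambda$ is zero or comparable to $cR^\alpha\epsilon^\beta$ on a box $[R_0,b_0]\times[\epsilon_0,\phi_0]$, with $R_0$ real. By (A3), $\int\lambda(R_0,\epsilon)\epsilon^{-2}d\epsilon$ is bounded, while $\phi_0/\epsilon_0\to\infty$. This forces $c\prec1$ if $\beta=1$. If $\beta\neq1$, it forces $c\epsilon^{\beta-1}\preceq1$ at both ends of the interval. In either case, on a smaller box,
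$$\lambda\le\eta R^\alpha\epsilon\quad\text{for some }\eta\prec1 .$$

Choose a new time $t=\int\phi$ growing so slowly that $\eta\le e^{-t}$ and $t\phi\le\phi_0$. Apply Lemma 4 with $R=\min(t,b_0)$ and $\epsilon=R\phi$. It gives $c_0\in K$ with $|E-c_0|\le\phi e^{-t/2}$. Subtract $c_0$ and pass to the new time, so that $|E|\le e^{-t/2}$.

Let $\sigma(R)^2$ be the maximum of $0$ and of $\Delta$ on $\{|z|\le R,\ |h|\le e^{-t/2}\}$. For real $R$, (A1) and (A2) give $\sigma(R)\in I$. Since $\sigma$ is zero or comparable to a monomial near the gap, $\sigma(b)\in I$ for some $b\succ1$. So
$$\dot E\le\sigma^2-\tfrac12|\nabla h|^2$$
for some $\sigma\in I$, which we enlarge so that $\sigma\ge e^{-t/8}$. Then
$$|\dot x|\le\sigma+|\nabla h|^2/\sigma\le3\sigma-2\dot E/\sigma .$$
Integration by parts gives $\int_t^\infty|\dot x|\preceq\int_t^\infty\sigma+e^{-t/4}$. ∎

### 4. The size of a solution

**Lemma 6.** *Suppose that $\rho$ is bounded by an element of $K$, and that $\rho\prec k$ fails for some $k\in K^{>0}$. Then $0<\limsup\rho/R<\infty$ for some $R\in K$.*

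*Proof.* Otherwise
$$A=\{a:\limsup\rho/a=\infty\},\qquad B=\{b:\rho\prec b\}$$
form a gap. We first record two facts, which also hold after any of the operations above.

**(i)** *Let $\beta>0$ be rational. Suppose that $b^\beta\succ b'$ and $b^{\beta-1}\notin I$ for $b\in B$ near the gap. Then, after subtracting an element of $K$ from $h$, we have $E\prec b^{\beta+1}$ for all $b\in B$.*

Indeed, the sets $Z(R,R^\beta)$ increase with $R$, and near the gap their components have continuous endpoints. So every component contains one of finitely many fixed points. By Lemma 4, $E$ is within $Cb^{\beta+1}$ of one of these points. One of them serves for all $b$.

**(ii)** *There are finitely many monomials $c_jR^{\beta_j}$ such that, near the gap, $G(\pm qR^2,R)\ge100\,qR$ unless $q$ is within a constant factor of one of them.*

Indeed, by (A3), an interval of values of $q$ on which the inequality fails has endpoints of bounded ratio.

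Let $\mathcal P=\{D\in K:e^DA=A\}$. This is a proper convex subgroup of $K$ that contains the bounded elements. For every $D>\mathcal P$ there is $a\in A$ with $ae^D\in B$.

**Case 1: for every $c\in K^{>0}$ there is $D>\mathcal P$ such that $ce^D$ and $ce^{-D}$ lie on the same side of the gap.**

Then there is no smallest order of magnitude outside $\mathcal P$. To see this, let $a\in A$ and $ae^D\in B$, and let $s$ be the supremum of the reals with $ae^{sD}\in A$. The hypothesis, applied to $c=ae^{sD}$, gives $\mathcal P<D_1\prec D$.

The logarithmic derivatives of $A$ and $B$ form a cut in $K$. Given $\omega_0=c^\dagger$, take $D$ as in the hypothesis. The cut is at distance at least $D'$ from $\omega_0$, and it lies in an interval of length $D'$. So $|\omega-\omega_0|$ varies by a bounded factor near the cut. By factorization, the same holds for every nonzero polynomial in $\omega$. Consequently
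$$e(R,\omega)=\min_{|z|=R}|\nabla h(z)+\omega z|/R$$
is zero or comparable to a monomial in $R$ on a box $[a,b]\times[\omega_1,\omega_2]$ around the two cuts. We may assume that it has a continuous semialgebraic minimizer $z(R,\omega)$ there.

Integrate $dh$ along the image under $z$ of the boundary of $[R,2R]\times[\omega_1,\omega_2]$. This closed path has length $O(R)$, and along it $dh=-\omega R\,dR+O(eR)|dz|$. We get $\omega_2-\omega_1\preceq e$. So $e\ge\phi$ near the cuts, where $\phi$ is a small real multiple of $\omega_2-\omega_1$. Note that $\int\phi>\mathcal P$.

Choose $a\in A$ and $b\in B$ near the gap with $(b/a)^\dagger\prec\phi$. Rescale by $a$ and pass to the time $\int\phi$. Now $1\in A$, $b^\dagger\prec1$, and $|\nabla h(z)|\ge|z|$ for $1\le|z|\le b$.

By (i) with $\beta=1$, we may assume $E\prec b^2$. By (ii), some real $q_0\ge1$ is not exceptional near the gap. Put $R=\max(|z|,\sqrt{|h(z)|/q_0})$. When $R$ is near the gap, we have $|\nabla h|\ge R$, and $\Delta\prec R^2$ by (A2). So for some $a\in A$ with $1\le a\le b$, along the solution,
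$$\dot E\le-\tfrac14|\nabla h|^2\le-\tfrac14R^2\qquad\text{whenever }R\ge a .$$

If $E\le-q_0a^2$ at a late time, then $|E|$ grows exponentially from then on, which contradicts $E\prec b^2$. Hence
$$V=E+\rho^2/16+q_0a^2\ge\rho^2/16 .$$
When $V>3q_0a^2$, we have $R>a$ and $\dot V\le-R^2/10\le-V/(30q_0)$. It follows that $\rho\preceq a$, contradicting $a\in A$.

**Case 2: otherwise.** After rescaling, the gap is the upper or the lower end of the group $e^{\mathcal P}$. If $\mathcal P$ consists of the bounded elements, either possibility contradicts Lemma 5. So we may choose the time $t$ in $\mathcal P$.

Call the elements of $e^{\mathcal P}$ *tame*. Call $k>0$ *slow* if $\int k\in\mathcal P$, and *fast* otherwise. The gap is invariant under positive powers. So (i), with $\beta=2$ at the upper end and $\beta=1/2$ at the lower end, lets us assume that $E\prec b$ for all $b\in B$.

*Two inequalities.* Let $z\in K^n$ have $R=(|z|^2+|h(z)|)^{1/2}$ tame. Put $\sigma=1+|R^\dagger|$ and $k^2=|z|^2+|h(z)|/\sigma$. Then $k^\dagger\preceq\sigma$, so (A1) and (A2) give $\Delta(z)\preceq\sigma^2k^2$.

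Let $\nu(R)\ge1$ be least such that
$$\Delta\le\nu|h|+\nu^2|z|^2\qquad\text{where }|z|^2+|h|=R^2 .$$
We have shown that $\nu(R)\preceq1+|R^\dagger|$ for tame $R$. Near the gap, $\nu(R)$ is comparable to a monomial, whose exponent must vanish by (A1). So a single slow $\nu\ge1$ serves near the gap.

In (ii), each monomial with $\beta_j=0$ is slow or fast. Each of the others is, near the gap, above a positive power or below a negative power of $\hat R$. Enlarging $\nu$, we find a fast $\phi$ and a real $\delta\in(0,1]$ such that no $q$ with $\nu\le q\le\min(\phi,\hat R^\delta)$ is exceptional near the gap.

Now pass to the time $\int\nu$, which again lies in $\mathcal P$. Rename $\phi/\nu$ as $\phi$, and halve $\delta$. Since $\nu^\dagger\prec\nu$, we obtain $a\in A$ such that, at late times,
$$\dot E\le-\tfrac12|\nabla h|^2+2(|E|+\rho^2)\qquad\text{whenever }\rho^2+|E|\ge a^2 .\tag{A4}$$
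At the upper end, a large enough $\nu$ lets us take $a=e^t$. Combining (A4) with (ii) gives
$$-\frac{\dot E}{|E|}\ge25\,\frac{|\nabla h|}{R}\ge2500\,q\qquad\text{if }R\ge\max(\rho,a)\text{ and }q=\frac{|E|}{R^2}\in[1,\min(\phi,\hat R^\delta)] .\tag{A5}$$
Recall also that $|\dot\rho|\le|\nabla h|$ and $\phi^\dagger\prec\phi$.

*The upper end.* Suppose that $-E\ge\rho^2+a^2$ at a late time $t_0$. For $t\ge t_0$, put
$$q=\min\bigl(\phi,\ |E/E(t_0)|^{\delta/4}\bigr),\qquad R^2=|E|/q .$$
Then $q\le R^\delta$. As long as $R\ge\max(\rho,a)$, (A5) gives $\dot R/R\ge\frac14|\dot E/E|$. Hence $\dot R\ge|\dot\rho|$ and $\dot R/R>1$, and the condition $R\ge\max(\rho,a)$ persists.

Since $|E|$ grows at rate at least $2500q$ and cannot blow up in finite time, $q$ reaches $\phi$. It then remains equal to $\phi$, because $\phi^\dagger\prec\phi$. So $|E|\succeq\exp\int\phi\in B$, a contradiction.

Therefore $V=E+2\rho^2+2a^2$ is eventually at least $\max(\rho^2+a^2,|E|)$. By (A4), $\dot V\le CV$ when $V\ge4a^2$. So $\rho\preceq e^{Ct}\in A$, again a contradiction.

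*The lower end.* Here $E\to0$ and $-a^\dagger$ is fast. Decrease $\phi$ so that $a_1=\exp(-\int\phi)\ge a^{1/2}$; note that $a_1\in A$.

If $-E\ge\rho^2+a^2$ at a late time, then (A5) with $q=1$ shows that $R=|E|^{1/2}$ increases forever, at least as fast as $\rho$ changes. This is absurd, so eventually
$$E>-\rho^2-a^2 .\tag{A6}$$
Put $q=\min(\phi,|E|^{-\delta/4})$ and $R^2=|E|/q$, so that $q\le R^{-\delta}$.

Suppose first that eventually $\rho\le\max(R,a_1)$. Whenever $R\ge a_1$, (A6) gives $E>0$, and (A5) gives $-\dot R/R\ge1250\,q$. If $R\geq a_1$ lasted forever, then $q$ would reach $\phi$ and remain there, as above, forcing $R\prec a_1$. Moreover $q=\phi$ when $R=a_1$, so $R$ cannot cross $a_1$ upwards. Hence eventually $\rho\le a_1$, contradicting $a_1\in A$.

So there are arbitrarily late times at which $\rho=\rho_0>\max(R,a_1)$. Put $W=E/\rho^2$. If $W\ge1$ at such a time, then $W\le\min(\phi,\rho_0^{-\delta/2})$. As long as $W\ge1$, (A5) with $R=\rho$ gives
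$$-\dot W/W\ge23\,|\nabla h|/\rho\ge2300\,W .$$
Thus $W$ decreases to $1$ in finite time. Meanwhile $\rho$ stays in $[\rho_0^{3/2},\rho_0^{1/2}]$, so (A5) remains applicable.

In any case, we reach a late time $t_1$ with $W\le1$ and $\rho\ge10a$. From then on, as long as $\rho\ge a$, (A5) and (A6) give $-2\le W\le1$. So $V=3\rho^2-E$ lies in $[2\rho^2,5\rho^2]$, and $\dot V\ge-12V$ by (A4). This yields $\rho\ge\frac12\rho(t_1)e^{-6(t-t_1)}$. Since $-a^\dagger\succ1$, the condition $\rho\ge a$ never fails. Hence $\rho\succeq e^{-6t}\in B$, the final contradiction. ∎

### 5. Interpolation

We use two results of Aschenbrenner, van den Dries and van der Hoeven.

First, maximal Hardy fields are *$H$-closed*, that is, they are $\omega$-free newtonian Liouville closed $H$-fields [19]. This property is first-order.

Second, let $K_0$ be an $H$-closed Hardy field. Let $\{y:y-y_m\preceq\delta_m\}$, with $\delta_{m+1}\prec\delta_m$, be nested balls in $K_0$ with empty intersection. Then every nonzero differential polynomial $P$ over $K_0$ has Newton degree $0$ in this cut. Explicitly, there are $m$ and a positive non-integrable $\phi\in K_0$ with the following property. When $P(y_m+\delta_mY)$ is written as a polynomial in $Y,\partial_\phi Y,\partial_\phi^2Y,\dots$, where $\partial_\phi=\phi^{-1}d/dt$, all its other coefficients are $\prec$ its constant term. Indeed, otherwise [18, Section 11.4] gives a proper immediate differentially algebraic asymptotic extension of $K_0$, which [18, Theorem 14.0.2] excludes.

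The next proof uses gluing in the manner of [20].

**Lemma 7.** *In this situation, let $K_0$ be countable, and let $g$ be a continuous germ with $|g-y_m|\le\delta_m$ for all $m$. Then some Hardy field containing $K_0$ contains a germ $y$ such that $g-y$ has arbitrarily large zeros.*

*Proof.* List the positive non-integrable elements of $K_0$ as $\phi_1,\phi_2,\dots$. For real $|s|\le1$, put $f_{m,s}=y_m+s\delta_m$.

For $l<m$, the function $(f_{m,s}-y_l)/\delta_l$ is a combination of two bounded elements of $K_0$. So there is a time $T_m$ after which, uniformly in $s$ and in $l<m$, it is bounded by $2$, and its first $m$ derivatives for each of $\partial_{\phi_1},\dots,\partial_{\phi_m}$ exist and are bounded by $1$.

There are also cutoffs that pass from $0$ to $1$ at arbitrarily late times and obey the same derivative bounds. To get them, compose a smooth step function with $\tau-\tau_0$. Here $\tau\in K_0$ tends to infinity, $\tau'\prec\phi_1,\dots,\phi_m$, and $\tau_0$ is a large real number.

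Let $y$ follow $f_{1,s_1},f_{2,s_2},\dots$ in turn, using such a cutoff after time $T_m$ to switch to $f_{m,s_m}$. Choose $s_m$ so that $y=g$ at some time larger than $m$ between two switches.

By Leibniz's rule, every $\partial_{\phi_i}^j\bigl((y-y_l)/\delta_l\bigr)$ is eventually bounded. So, for each nonzero differential polynomial $P$ over $K_0$, the germ $P(y)$ is asymptotic to a nonzero element of $K_0$. Hence $y$ generates a Hardy field over $K_0$. ∎

*Proof of Proposition 1.* Choose a maximal Hardy field $K$ and a set $J\subset\{1,\dots,n\}$, with $J$ as large as possible, such that for each $i\in J$ there is $y_i\in K$ for which $\gamma_i-y_i$ has arbitrarily large zeros. Suppose that $\gamma\notin K^n$.

Let $z\in K^n$ be bounded. Then $x=\gamma-z$ solves a system $\dot x=-\nabla h(x)$ over $K$. We claim that $x$ is not $\prec$ all positive elements of $K$. If it were, Lemma 4 with $\epsilon=R^{1/2}$ and $R$ arbitrarily small would give $\nabla h(0)=0$. Then $z$ would be a second solution of the original equation, and Gronwall's inequality would give $|x|\succeq e^{-Ct}$, a contradiction.

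By Lemma 6, followed by Lemma 5 after rescaling, there is $\delta(z)\in K^{>0}$ such that $(\gamma-z)/\delta(z)$ tends to a vector $e$ with $|e|=1/2$. The point $z^+=z+\delta(z)e$ then satisfies $\delta(z^+)\prec\delta(z)$.

Take a countable elementary substructure $K_0$ of $K$ that contains the $y_i$ and is closed under $z\mapsto\delta(z)$ and $z\mapsto z^+$. Choose bounded $z_m\in K_0^n$ such that the scales $\delta_m=\delta(z_m)$ decrease strictly in order of magnitude and eventually go below every $\delta(z)$ with $z\in K_0^n$. Then no $z\in K_0^n$ satisfies $\gamma-z\preceq\delta_m$ for all $m$.

For $i\in J$, the quotient $(y_i-z_{m,i})/\delta_m$ lies in $K$ and is bounded at the zeros of $\gamma_i-y_i$. It is therefore bounded, and $\gamma_i-y_i\preceq\delta_m$ for all $m$.

Hence there is $j\notin J$ for which the balls of radius $\delta_m$ around $z_{m,j}$ have empty intersection in $K_0$. Lemma 7 provides a germ $y_j$ such that $\gamma_j-y_j$ has arbitrarily large zeros. A maximal Hardy field containing $K_0$ and $y_j$ contradicts the choice of $J$. ∎
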